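\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,mathtools}
\usepackage{enumitem}
\setlist[enumerate]{format=\normalfont}
\usepackage[colorlinks=true,linkcolor=purple,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{construction}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Dfd}{\mathrm{D}_{\mathrm{fd}}}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Ainf}{\mathrm{A}_\infty}
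\newcommand{\cA}{\mathscr{A}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cI}{\mathscr{I}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cR}{\mathscr{R}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\sfl}{\mathsf{l}}
\newcommand{\sfC}{\mathsf{C}}
\newcommand{\sfL}{\mathsf{L}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\Gin}{\mathbf{\Gamma}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Qcoh}{Qcoh}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
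\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title{Calabi--Yau 3-fold models for all quivers with potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that every quiver with potential is geometric. For any finite quiver and any polynomial potential, we construct a smooth quasi-projective 3-fold with trivial canonical bundle, and a fully faithful functor from the derived category of the Ginzburg DG-algebra to that of the 3-fold, under which finite dimensional modules over the Jacobi algebra become compactly supported sheaves. Nothing is assumed about the quiver, the shape of the potential, or the growth of the Jacobi algebra. This settles the existence of B-side models for Ginzburg categories, which Brown and Wemyss had established for necklace potentials on the two-loop quiver. It follows that the completed Jacobi algebra of any such potential of order at least three is the noncommutative deformation algebra of a collection of sheaves, and that every stack of representations of a Jacobi algebra is an open substack of a moduli stack of sheaves. The 3-folds are glued from two copies of the canonical bundle of a rational surface, and the potential is encoded in the incidences of a configuration of curves of genus one.
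\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The deformation theory of sheaves on a Calabi--Yau 3-fold is governed by a quiver with potential, and much of what is known about flops, Donaldson--Thomas invariants and D-branes rests on this passage from geometry to algebra. Far less is known about the opposite direction. Starting from a quiver $Q$ with potential $W$, Ginzburg \cite{Ginz} builds a 3-CY category $\cD_W$, and the problem is to decide when $\cD_W$ can be found inside the derived category of an actual 3-fold.

Brown and Wemyss \cite[6.6]{BW1} solve this, using a smooth rational curve, when $Q$ is the two-loop quiver and $W$ is a combination of their free necklace polynomials. In degree $n$ these span a space of dimension $n+1$, whereas the potentials of degree $n$ span a space of dimension at least $2^n/n$. They suggest that some potentials may not be realisable, and leave open what the restrictions could be.

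\medskip
We show that, once sheaves supported on surfaces are allowed, there are no restrictions at all. Every polynomial potential on every finite quiver is realised, exactly rather than up to some order or up to extra variables, and with all of its representations rather than only the nilpotent ones.

\subsection{Geometric Setup}\label{subsec:geo}
Let $S$ be a smooth projective rational surface, and $D=\{t=0\}$ a reduced curve in $S$, not necessarily connected, whose dualising sheaf is trivial. Choose a section $\eta$ of $\omega_S(D)$ that vanishes nowhere on $D$. Thus $\eta/t$ is a $2$-form with simple poles along $D$. Let $\cX$ be obtained from two copies of the total space $\Tot(\omega_S)$, by gluing them over $S\setminus D$ along the fibrewise translation
\begin{equation}\label{eq:glue}
v\longmapsto v-\eta/t.
\end{equation}
As shown in \ref{lem:X}, this is the same as the hypersurface $ty=z(z-\eta)$ in a rank two vector bundle over $S$. It is a smooth, quasi-projective, rational and simply connected 3-fold with $\omega_\cX\cong\cO_\cX$, and the projection $\pi\colon\cX\to S$ is affine.

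Every 3-fold constructed in this paper has this form, and every connected component of $D$ is isomorphic to the union of a conic and a tangent line.

\subsection{Quivers with Potential}
Let $Q$ be a finite quiver, where loops and $2$-cycles are allowed, and let $W$ be a finite linear combination of cycles in $Q$. The \emph{Ginzburg DG-algebra} $\Gin=\Gin(Q,W)$ is the path algebra on the arrows $\alpha$ of $Q$ in degree $0$, reversed arrows $\alpha^*$ in degree $-1$, and a loop $\xi_v$ at each vertex $v$ in degree $-2$, with
\[
d\alpha^*=\partial_\alpha W\qquad\text{and}\qquad d\xi_v=\textstyle\sum_\alpha e_v[\alpha,\alpha^*]e_v .
\]
Here $\partial_\alpha$ is the cyclic derivative. The \emph{Jacobi algebra} is $\Jac(W)=\mathrm{H}^0(\Gin)=\C Q/(\partial_\alpha W)$. Neither algebra is completed. The modules over $\Jac(W)$ form the heart of the standard t-structure on $\D(\Gin)$, and $\Dfd(\Gin)$ denotes the subcategory of objects with finite dimensional total cohomology.

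If $W$ contains no cycles of length one, then each vertex $v$ carries a one-dimensional module $\sfS_v$ on which all arrows act as zero. The $\sfS_v$ generate the category $\cD_W\subseteq\Dfd(\Gin)$ mentioned above.

\subsection{Main Results}
The following is the main theorem.

\begin{thm}[\ref{thm:main}]\label{thm:intro}
For every finite quiver $Q$ and every polynomial potential $W$, there is a \textnormal{3}-fold $\pi\colon\cX\to S$ as in \S\ref{subsec:geo} and a fully faithful functor
\[
\Phi\colon\D(\Gin(Q,W))\hookrightarrow\D(\Qcoh\cX)
\]
with the following properties.
\begin{enumerate}
\item $\Phi$ lifts to the \textnormal{DG}-enhancements, commutes with direct sums, and has a left adjoint.
\item $\Phi$ is t-exact, and so sends $\Jac(W)$-modules to sheaves.
\item If $N$ is a $\Jac(W)$-module of dimension $n<\infty$, then $\Phi(N)$ is a coherent sheaf with compact support, and $\pi_*\Phi(N)$ is a vector bundle of rank $3n$ on $S$.
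\end{enumerate}
\end{thm}

In particular, $\D(\Gin)$ is always a localisation of the derived category of a smooth Calabi--Yau 3-fold. The theorem applies, for instance, to the potential $xyxy-x^2y^2$, which is not a combination of necklace polynomials, to a general potential of any degree in any number of variables, and to any acyclic quiver.

\subsection{Corollaries}
The first consequence removes the hypothesis on $W$, and on $Q$, from \cite[6.6]{BW1}.

\begin{cor}[\ref{cor:mirror}]
For every $(Q,W)$, the category $\Dfd(\Gin)$ is equivalent to a full triangulated subcategory of $\Db(\coh\cX)$, consisting of compactly supported objects, for some smooth quasi-projective Calabi--Yau \textnormal{3}-fold $\cX$.
\end{cor}

The second says that noncommutative (NC) deformation theory on 3-folds produces every potential.

\begin{cor}[\ref{cor:NC}]
If all cycles in $W$ have length at least three, then there is a simple collection of compactly supported sheaves $\{\cF_v\}_{v\in Q_0}$ on a smooth Calabi--Yau \textnormal{3}-fold, whose $\Ainf$-algebra of extensions is that of $(Q,W)$, and whose \textnormal{NC} deformation algebra is the completion of $\Jac(W)$.
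\end{cor}

By finite determinacy, this includes all formal potentials of order at least three whose complete Jacobi algebra is finite dimensional (\ref{rem:formal}). The third consequence is global, and uses the fact that $\Gin$ has not been completed.

\begin{cor}[\ref{cor:moduli}]
For every dimension vector, the stack of representations of $\Jac(W)$ is an open substack of the stack of compactly supported coherent sheaves on $\cX$.
\end{cor}

\subsection{Method and Earlier Work}
The B-side models known to us are all for special classes of $(Q,W)$. Besides \cite{BW1}, they include toric 3-folds, via dimer models \cite{Broomhead}, and canonical bundles of surfaces and their torsors \cite{Segal,Keller,KM}. For one-vertex quivers, the realisation conjecture of \cite[1.11]{BW2} concerns complete Jacobi algebras of at most linear growth. These have recently been realised by contractible curves; see the classification of flops \cite{BW3,Wemyss} and Bi \cite{Bi}. On the A-side, Smith \cite{Smith1,Smith2} realises quivers arising from triangulated surfaces. If the Calabi--Yau condition and the bound on the dimension are both dropped, then Orlov \cite{Orlov2} embeds the perfect complexes over any finite dimensional algebra into the derived category of a smooth projective variety.

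\medskip
The proof of \ref{thm:intro} has three steps.
\begin{enumerate}
\item In \S\ref{sec:encode}, representations of $Q$ are rewritten as configurations of subspaces and quotients of a single vector space, subject only to incidence conditions. Some of the vertices carry a loop, and matters are arranged so that the trace of one such loop is $W$, while all the others are constant.
\item In \S\ref{sec:3fold}, the incidences are realised on a rational surface $S$. Subspaces correspond to exceptional divisors, quotients correspond to the components of $D$, and each loop is the coordinate on the Picard group $\mathbb{G}_a$ of a component.
\item In \S\ref{sec:embed}, we show that the gluing \eqref{eq:glue} turns on a potential that is linear in the loops. This needs no computation of $\Ainf$-products. The potential is a priori a sum of polynomials, one in each loop, and since $\pi$ is affine none of these can have a critical point.
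\end{enumerate}

Several of the ingredients are borrowed. Step (1) uses von Staudt's constructions of sums and products, which underlie the universality theorems of Mn\"ev \cite{Mnev} and Vakil \cite{Vakil}; see \cite{KPY} for noncommutative versions. That every finitely presented algebra is, up to Morita equivalence, a localisation of a finite dimensional algebra of global dimension at most two is due to Neeman--Ranicki--Schofield \cite{NRS}. What is needed here is that the construction is exact at the derived level, and that it fits on a surface. The formalism of deformed Calabi--Yau completions is due to Keller \cite{Keller}, and Kinjo--Masuda \cite{KM} identify such completions with torsors under the canonical bundle. Our \ref{prop:model} is an analogue of their theorem for an order on a surface. The equation of $\cX$ is modelled on Danielewski's surfaces \cite{Fieseler}, and the relation between Higgs fields with prescribed residues and sheaves on a modified total space is familiar one dimension lower, see e.g.\ \cite{DDP}.

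\subsection{Limits}
The form of \ref{thm:intro} is largely forced, as explained in \ref{prop:limits}. Sheaves supported on curves cannot suffice, the 3-fold must vary with the quiver, and the analogous statement in dimension two is false. A version for projective $\cX$ would produce Calabi--Yau 3-folds of arbitrarily large Picard number.

We make no claim about which potentials arise from rational curves. Note also that $\Phi$ identifies $\Ainf$-structures, but we do not compare the two Calabi--Yau pairings.

\subsection*{Conventions}
We work over $\C$, and unadorned tensor products are over $\C$ or the structure sheaf, according to context. Modules are left modules unless stated otherwise, and paths compose from right to left. For a module $N$ over a quiver algebra, $N_x=e_xN$ is the space at the vertex $x$. A Calabi--Yau 3-fold is a smooth 3-fold with trivial canonical bundle.

\section{Setup and Preliminaries}\label{sec:prelim}

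This section sets up the formalism that moves a potential from one category to another. Apart from \ref{prop:gor}, it is a mild variant of \cite[\S3--\S5]{Keller}. Proofs are included because the DG-algebra appearing in \S\ref{sec:3fold} is not assumed to be smooth. In this section, all tensor products over DG-algebras are derived.

\subsection{Twisted Tensor Algebras}
A \emph{twist} on a DG-algebra $A$ is a pair $(\Theta,c)$, where $\Theta$ is an $A$-bimodule and $c\colon\Theta\to A[1]$ is a morphism in the derived category of bimodules. Represent $\Theta$ by a semi-free bimodule and $c$ by a closed bimodule map of degree one. Write $T_A(\Theta,c)$ for the tensor algebra of $\Theta$ over $A$, with the differential that extends $d_A$ and sends $\theta\in\Theta$ to $d\theta+c(\theta)$.

Homotopic choices of $c$ give isomorphic DG-algebras. Filtering by tensor length shows that a quasi-isomorphism of semi-free bimodules, compatible with $c$, gives a quasi-isomorphism of tensor algebras. Hence $\D(T_A(\Theta,c))$, together with its restriction functor to $\D(A)$, depends only on the isomorphism class of the twist. All this applies equally to small DG-categories.

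\begin{lemma}\label{lem:recognise}
Let $R$ be a \textnormal{DG}-algebra with an exhaustive multiplicative filtration by subcomplexes $A=R_0\subseteq R_1\subseteq\hdots$, and set $\Theta=R_1/R_0$. Suppose that multiplication induces quasi-isomorphisms $\Theta^{\otimes_An}\to\gr_nR$ for all $n$. Then there is a twist $(\Theta,c)$ and a quasi-isomorphism $T_A(\Theta,c)\to R$ extending the inclusion of $A$.
\end{lemma}
\begin{proof}
Take a semi-free resolution $\Theta'\to R_1/R_0$, and lift it to a map $s\colon\Theta'\to R_1$ of graded bimodules. Then $c=ds-sd$ is closed of degree one and lands in $A$, and $s$ extends to a filtered map of DG-algebras $T_A(\Theta',c)\to R$. By hypothesis this is a quasi-isomorphism on each graded piece, and so is a quasi-isomorphism.
\end{proof}

\subsection{Embeddings}
Let $\cM$ be an $A$-$B$-bimodule that is perfect as a right $B$-module, and set $\cM^\vee=\RHom_{B^{\op}}(\cM,B)$. The functor $\iota=\cM\otimes_B-\colon\D(B)\to\D(A)$ has left adjoint $\cM^\vee\otimes_A-$.

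\begin{defin}
We call $\cM$ an \emph{embedding} if $\iota$ is fully faithful, equivalently if the counit $\cM^\vee\otimes_A\cM\to B$ is a quasi-isomorphism. In this case, the \emph{transfer} of a twist $(\Theta,c)$ on $A$ is the twist $(\Theta_B,c_B)$ on $B$ obtained by applying $\cM^\vee\otimes_A-\otimes_A\cM$ to $c$.
\end{defin}

\begin{lemma}\label{lem:test}
Suppose that $B$ is an ordinary algebra and $\cM$ is perfect over $B$. If the natural map $\Hom_B(B,N)\to\RHom_A(\iota B,\iota N)$ is an isomorphism for every $B$-module $N$, then $\cM$ is an embedding.
\end{lemma}
\begin{proof}
By adjunction, the cone $Z$ of the counit satisfies $\RHom_B(Z,N)=0$ for every module $N$. Taking $N$ to be an injective cogenerator shows that $Z$ is acyclic.
\end{proof}

Given an embedding, take $\cM$ to be semi-free, and let $\mathcal{C}$ be the DG-category of right $B$-modules with the two objects $\cM$ and $B$. There are DG-functors
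\begin{equation}\label{eq:zigzag}
A\longrightarrow\mathcal{C}\longleftarrow B.
\end{equation}
The second is a Morita equivalence since $\cM$ is perfect, and under it restriction along the first becomes $\iota$. In particular \eqref{eq:zigzag} induces a map on Hochschild homology
\[
\tr_\cM\colon\HH_*(A)\to\HH_*(B),
\]
which commutes with Connes' operator $\sfd\colon\HH_0\to\HH_1$. If $A$ and $B$ are ordinary algebras and $\cM$ is projective over $B$, then on $\HH_0$ this sends $a$ to the trace of its action on $\cM$.

\begin{prop}\label{prop:lift}
For any embedding $\cM$ and twist $(\Theta,c)$ on $A$, there is a fully faithful functor
\[
\D(T_B(\Theta_B,c_B))\to\D(T_A(\Theta,c))
\]
which agrees with $\iota$ after restricting to $B$ and $A$. It lifts to the \textnormal{DG}-enhancements, commutes with direct sums, and has a left adjoint.
\end{prop}
\begin{proof}
Consider first a DG-functor $A\to\mathcal{C}$ for which restriction is fully faithful, so that $\mathcal{C}\otimes_A\mathcal{C}\cong\mathcal{C}$. Take $\Theta$ to be semi-free, set $\Theta'=\mathcal{C}\otimes_A\Theta\otimes_A\mathcal{C}$, and let $c'$ be induced by $c$. The functor extends to $R=T_A(\Theta,c)\to R'=T_{\mathcal{C}}(\Theta',c')$. As for any tensor algebra, there is an exact sequence
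\begin{equation}\label{eq:ses}
0\to R\otimes_A\Theta\otimes_AR\to R\otimes_AR\to R\to0,
\end{equation}
in which $1\otimes\theta\otimes1\mapsto\theta\otimes1-1\otimes\theta$. This is a chain map since $c(\theta)\otimes1=1\otimes c(\theta)$. Moreover $R$ is semi-free over $A$ on either side, so the terms are the derived tensor products. Applying $R'\otimes_R-\otimes_RR'$ gives a triangle
\[
R'\otimes_A\Theta\otimes_AR'\to R'\otimes_AR'\to R'\otimes_RR'\to
\]
which maps to the analogue of \eqref{eq:ses} for $R'$ over $\mathcal{C}$. This map is an isomorphism on the first term by the definition of $\Theta'$, and on the second since $\mathcal{C}\otimes_A\mathcal{C}\cong\mathcal{C}$. Thus $R'\otimes_RR'\cong R'$, and so restriction $\D(R')\to\D(R)$ is fully faithful.

If $A\to\mathcal{C}$ is a Morita equivalence, then filtering by tensor length shows that $R\to R'$ is a quasi-isomorphism on morphism complexes. Hence the left adjoint of restriction is also fully faithful, and restriction is an equivalence.

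Now apply these two facts to the two functors in \eqref{eq:zigzag}. Under the Morita equivalence, the twist $(\Theta',c')$ on $\mathcal{C}$ corresponds to $(\Theta_B,c_B)$. The resulting functor is an equivalence followed by a restriction, so has the stated properties.
\end{proof}

\subsection{Calabi--Yau Completions}
Write $A^e=A\otimes A^{\op}$ and $A^!=\RHom_{A^e}(A,A^e)$. If $A$ is smooth, meaning perfect over $A^e$, then morphisms $A^![2]\to A[1]$ are the same as classes $c\in\HH_1(A)$. Keller's deformed 3-Calabi--Yau completion is
\[
\Pi(A,c)=T_A(A^![2],c).
\]
By \cite[6.3]{Keller}, for any quiver with potential there is a quasi-isomorphism, compatible with the maps from $\C Q$,
\begin{equation}\label{eq:Keller}
\Pi(\C Q,\sfd W)\simeq\Gin(Q,W).
\end{equation}
Rescaling the $\alpha^*$ and $\xi_v$ shows that $\Gin(Q,\gamma W)\cong\Gin(Q,W)$ for any $\gamma\in\C^\times$, so sign conventions play no role.

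\begin{lemma}[Keller]\label{lem:smooth}
If $A$ is smooth and $\cM$ is an embedding, then $B$ is smooth, and the transfer of $(A^![2],c)$ is isomorphic to $(B^![2],\tr_\cM c)$.
\end{lemma}
\begin{proof}
By \eqref{eq:zigzag} it is enough to treat a DG-functor $A\to\mathcal{C}$ with $\mathcal{C}\otimes_A\mathcal{C}\cong\mathcal{C}$. Induction of bimodules sends the perfect bimodule $A$ to $\mathcal{C}$. Hence $\mathcal{C}$ is smooth, and induction sends $A^!$ to $\mathcal{C}^!$. For any $\mathcal{C}$-bimodule $Y$, the adjunction $\RHom(A^!,Y)\cong\RHom(\mathcal{C}^!,Y)$ is then the natural map $A\otimes_{A^e}Y\to\mathcal{C}\otimes_{\mathcal{C}^e}Y$. Now take $Y=\mathcal{C}$.
\end{proof}

The next result replaces smoothness of $A$ by Serre duality. Write $A^*=\Hom_\C(A,\C)$.

\begin{prop}\label{prop:gor}
Suppose that $\mathrm{H}^*(A)$ is finite dimensional, and that $A^*\otimes_A\Theta\cong A[2]$ as bimodules. If $\cM$ is an embedding that is perfect over $A\otimes B^{\op}$, then $\Theta_B\cong B^![2]$.
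\end{prop}
\begin{proof}
Consider the $B$-$A$-bimodule $\cM^!=\RHom_{A\otimes B^{\op}}(\cM,A\otimes B)$. Since $\cM$ is perfect, for any $A$-module $Y$ there is an isomorphism
\[
\cM^!\otimes_AY\cong\RHom_{A\otimes B^{\op}}(\cM,Y\otimes B),
\]
which respects the left action of $B$ and any right action on $Y$. Take $Y=A^*$. As $\mathrm{H}^*(A)$ is finite dimensional, $A^*\otimes B\simeq\Hom_\C(A,B)$, and so $\cM^!\otimes_AA^*\cong\cM^\vee$. Tensoring with $\Theta$ gives $\cM^\vee\otimes_A\Theta\cong\cM^![2]$. Next take $Y=\cM$. Since $\cM\otimes B=\iota(B\otimes B)$, adjunction gives
\[
\cM^!\otimes_A\cM\cong\RHom_{B^e}(\cM^\vee\otimes_A\cM,B\otimes B)\cong B^!.
\]
Combining, $\Theta_B=\cM^\vee\otimes_A\Theta\otimes_A\cM\cong B^![2]$.
\end{proof}

\section{Encoding the Potential}\label{sec:encode}

This section is linear algebra. It introduces a class of algebras $B_\cI$ whose relations are simple enough to be realised on a surface, then shows in \ref{thm:encode} that every path algebra embeds into one of them, in such a way that a single loop computes any prescribed element.

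\subsection{Incidence Data}
\begin{defin}\label{def:incidence}
An \emph{incidence datum} $\cI$ consists of finite sets $P$ of \emph{sources} and $J$ of \emph{sinks}, and for each $j\in J$ a subset $P_j\subseteq P$ and an injective map $\sfl_j\colon P_j\to\C\times\{0,1\}$. We call $\sfl_j(p)$ the \emph{label} of $p$ at $j$. The algebra $B_\cI$ is the path algebra of the quiver with vertices $P\sqcup\{o\}\sqcup J$ and arrows
\[
a_p\colon p\to o,\qquad b_j,b_j'\colon o\to j,\qquad u_j\colon j\to j,
\]
modulo the relations $\ev_j(\sfl_j(p))\,a_p=0$ for all $j\in J$ and $p\in P_j$, where
\begin{equation}\label{eq:ev}
\ev_j(\theta,\varepsilon)=b_j'+(\theta+\varepsilon u_j)b_j.
\end{equation}
\end{defin}

For $B_\cI$-modules $M$ and $N$, let $\sfC_\cI(M,N)$ be the complex in degrees $0,1,2$
\[
\bigoplus_{x}\Hom(M_x,N_x)\to\bigoplus_{a\colon x\to x'}\Hom(M_x,N_{x'})\to\bigoplus_{j\in J,\ p\in P_j}\Hom(M_p,N_j),
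\]
whose first two sums are over vertices and arrows. The first differential sends $\varphi$ to $(a\varphi-\varphi a)_a$. Write $\dot a$ for the component of a $1$-cochain at an arrow $a$. If $\sfl_j(p)=(\theta,\varepsilon)$, then the $(j,p)$-component of the second differential is the linearised relation
\begin{equation}\label{eq:linearised}
\ev_j(\theta,\varepsilon)\,\dot a_p+\big(\dot b'_j+(\theta+\varepsilon u_j)\dot b_j+\varepsilon\dot u_jb_j\big)a_p.
\end{equation}

\begin{lemma}\label{lem:BI}
The algebra $B_\cI$ is smooth, $\sfC_\cI(M,N)$ computes $\RHom(M,N)$, and every class in $\HH_1(B_\cI)$ has the form $\sfd\big(\sum_jg_j(u_j)\big)$ for polynomials $g_j$ without constant term.
\end{lemma}
\begin{proof}
Consider the DG path algebra in which each relation is the differential of a new arrow of degree $-1$. Its only components with terms in negative degree are those from $p$ to $j$ with $p\in P_j$. These are the complexes $\C[u_j]\to\C[u_j]^{2}$ given by $(1,\theta+\varepsilon u_j)$, which is injective. So this DG-algebra is a resolution of $B_\cI$. It follows that $B_\cI$ has the standard projective bimodule resolution of length two, with generators indexed by vertices, arrows and relations. This proves the first two claims.

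In the resulting Hochschild complex, an arrow or relation from $x$ to $x'$ contributes $e_xB_\cI e_{x'}$, which is zero unless $x=x'$. Hence $\HH_1(B_\cI)=\bigoplus_j\HH_1(\C[u_j])$. In characteristic zero, $\sfd\colon\C[u]\to\HH_1(\C[u])$ is surjective.
\end{proof}

\subsection{Two Moves}
For the rest of this section fix a quiver $Q$. Let $V=(\C Q)^{3}$ be the free right $\C Q$-module with basis $\bfe_1,\bfe_2,\bfe_3$, and set $V_i=\bfe_i\C Q$.

A \emph{configuration} is an incidence datum $\cI$ together with a $B_\cI$-$\C Q$-bimodule $\cV$, such that $\cV_o=V$, each $\cV_x$ is finitely generated projective over $\C Q$, and each $a_p\colon\cV_p\to V$ is a split injection. Configurations can be enlarged in the following two ways.

\begin{defin}\label{def:moves}
Let $(\cI,\cV)$ be a configuration.
\begin{enumerate}
\item A \emph{source move} chooses a subset $J_0\subseteq J$, and for each $j\in J_0$ a label $\sfl_j$ not yet used at $j$, such that
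\[
(\ev_j(\sfl_j))_{j\in J_0}\colon V\to\textstyle\bigoplus_{j\in J_0}\cV_j
\]
is surjective. It adds a source $p$ having these labels, with $a_p$ the inclusion of the kernel.
\item A \emph{sink move} adds a sink $j$. It chooses $P_j=P_j^0\sqcup P_j^1\subseteq P$, distinct labels $(\theta_p,\varepsilon)$ for $p\in P^\varepsilon_j$, a finitely generated projective module $\cV_j$, and maps $b_j,b'_j\colon V\to\cV_j$, such that
\begin{equation}\label{eq:sinkA}
0\to\bigoplus_{p\in P_j^0}\cV_p\xrightarrow{\ \binom{\theta_pa_p}{a_p}\ }V\oplus V\xrightarrow{\ (b_j\ b_j')\ }\cV_j\to0
\end{equation}
is exact, and
\begin{equation}\label{eq:sinkB}
(b_ja_p)\colon\textstyle\bigoplus_{p\in P_j^1}\cV_p\to\cV_j\quad\text{is an isomorphism.}
\end{equation}
The loop $u_j$ is then the unique endomorphism of $\cV_j$ for which the relations indexed by $P_j^1$ hold.
\end{enumerate}
\end{defin}

For a $\C Q$-module $M$, abbreviate $\cV\otimes_{\C Q}M$ to $\cV M$. The point of the moves is that they do not alter extension groups.

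\begin{lemma}\label{lem:moves}
Suppose that $(\cI',\cV')$ is obtained from $(\cI,\cV)$ by a move. Then for all $\C Q$-modules $M$ and $N$, the projection
\[
\sfC_{\cI'}(\cV'M,\cV'N)\to\sfC_\cI(\cV M,\cV N)
\]
is a quasi-isomorphism. In particular, if $\cV$ is an embedding then so is $\cV'$.
\end{lemma}
\begin{proof}
The projection is a surjective chain map, so we show that its kernel is acyclic. For a source move, the kernel is obtained by applying $\Hom(\cV'_pM,-)$ to
\[
\cV'_pN\to VN\to\textstyle\bigoplus_{j\in J_0}\cV_jN.
\]
This is a short exact sequence, since before tensoring with $N$ it is split exact.

For a sink move, the kernel has components $\varphi_j$ in degree zero, $(\dot b_j,\dot b_j',\dot u_j)$ in degree one, and one for each $p\in P_j$ in degree two. By \eqref{eq:linearised}, the component $\dot u_j$ and the components indexed by $P^1_j$ form a subcomplex, with differential $\dot u_j\mapsto(\dot u_jb_ja_p)_p$. This subcomplex is acyclic by \eqref{eq:sinkB}. Up to sign, the quotient is obtained from the split exact sequence \eqref{eq:sinkA} by tensoring with $M$ and applying $\Hom(-,\cV'_jN)$, and so is also acyclic.

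The last statement follows from \ref{lem:test} and \ref{lem:BI}.
\end{proof}

We will need just two kinds of sink. Say that an endomorphism of a module is \emph{constant} if the module is a finite direct sum of submodules, on each of which it acts by a scalar.

\begin{construction}[Quotient sinks]\label{con:quotient}
Suppose that $I$ and $I'$ are disjoint sets of sources such that $\bigoplus_{p\in I\sqcup I'}\cV_p\to V$ is an isomorphism. Let $L\subseteq V$ be the image of $\bigoplus_{p\in I}\cV_p$. First apply a source move with $J_0=\emptyset$, which adds a source $p_0$ with $\cV_{p_0}=V$. Then add a sink $j$, with $\cV_j=V/L$, with $b_j$ the projection, and with $b'_j=0$. Here
\begin{itemize}
\item $P_j^0=\{p_0\}\sqcup I$, where $\theta_{p_0}=0$ and the other $\theta_p$ are distinct and non-zero;
\item $P_j^1=I'$, with any distinct $\theta_p$.
\end{itemize}
The source $p_0$ maps isomorphically onto $0\oplus V$ in \eqref{eq:sinkA}, so exactness is clear, as is \eqref{eq:sinkB}. The loop $u_j$ acts as $-\theta_p$ on the image of $\cV_p$ for $p\in I'$, so is constant. For $\theta\neq0$ the map $\ev_j(\theta,0)=\theta b_j$ is surjective with kernel $L$.
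\end{construction}

For $f\in\C Q$ and $\{i,k,l\}=\{1,2,3\}$, consider the graph
\[
\sfL_{ik}(f)=(\bfe_i-\bfe_kf)\,\C Q\subseteq V.
\]
This is a direct summand of $V$, with complement $V_k\oplus V_l$.

\begin{construction}[Rulers]\label{con:ruler}
Let $w\in\C Q$, and suppose that there are six distinct sources with the images listed below. Give them the indicated labels.
\[
\begin{array}{r|cccccc}
\text{image}&\sfL_{21}(0)&\sfL_{21}(1)&\sfL_{21}(2)&V_3&V_3&\sfL_{21}(w)\\
\hline
\text{label}&(0,0)&(1,0)&(2,0)&(3,0)&(4,0)&(0,1)
\end{array}
\]
Set $\cV_j=\C Q$, $b_j=(0,1,0)$ and $b_j'=(1,0,0)$. In \eqref{eq:sinkA}, the first five sources give the scalar vectors
\[
(-\theta^2,\theta,0\,;-\theta,1,0)\ \text{ for }\theta=0,1,2,\qquad(0,0,\theta\,;0,0,1)\ \text{ for }\theta=3,4.
\]
These are linearly independent and are killed by $(0,1,0\,;1,0,0)$, so \eqref{eq:sinkA} is exact. Since $b_j(\bfe_2-\bfe_1w)=1$, condition \eqref{eq:sinkB} holds, and the last relation reads $u_j-w=0$. We call the resulting sink a \emph{ruler for $w$}. It satisfies
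\[
u_j=w\qquad\text{and}\qquad\ev_j(\theta,0)=(1,\theta,0).
\]
\end{construction}

\subsection{The Initial Configuration}\label{subsec:initial}
This is built in three stages.
\begin{enumerate}
\item Start with no sinks, and with a \emph{coordinate source} $e_v\C Q\to\bfe_ie_v\C Q$ for each pair $(i,v)\in\{1,2,3\}\times Q_0$.
\item For each $(i,v)$, use \ref{con:quotient} to add a \emph{coordinate sink} with $I'=\{(i,v)\}$, and with $I$ consisting of all the other coordinate sources.
\item Consider the triples $(1,v)\xrightarrow{f}(i,v')$ given by
\[
(1,v)\xrightarrow{e_v}(2,v),\qquad(1,v)\xrightarrow{e_v}(3,v),\qquad(1,v)\xrightarrow{\alpha}(2,v')
\]
for all vertices $v$ and all arrows $\alpha\colon v\to v'$ of $Q$. For each, add a \emph{graph source} $e_v\C Q\to V$, $m\mapsto(\bfe_1-\bfe_if)m$. Give it an unused label of the form $(\theta,0)$ at every coordinate sink other than $(1,v)$ and $(i,v')$. The new relations clearly hold.
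\end{enumerate}

\begin{lemma}\label{lem:initial}
The initial configuration is an embedding.
\end{lemma}
\begin{proof}
Let $M$ and $N$ be $\C Q$-modules. After stage (1), the complex $\sfC$ has cohomology only in degree zero, where it is $\bigoplus_{(i,v)}\Hom(M_v,N_v)$. By \ref{lem:moves} the same holds after stage (2).

The complex at stage (3) surjects onto that at stage (2). The kernel is the sum, over all triples $(1,v)\xrightarrow{f}(i,v')$, of $\Hom(M_v,-)$ applied to
\[
N_v\to N^3\to N^3/(\bfe_1N_v\oplus\bfe_iN_{v'}).
\]
This last complex has cohomology only in the middle, where $\bfe_1n+\bfe_in'\mapsto fn+n'$ identifies it with $N_{v'}$. By the long exact sequence, the cohomology at stage (3) is the kernel and cokernel of the connecting map
\[
\bigoplus_{(i,v)}\Hom(M_v,N_v)\to\bigoplus_{(1,v)\xrightarrow{f}(i,v')}\Hom(M_v,N_{v'}),\qquad\varphi\mapsto(\varphi_{i,v'}f-f\varphi_{1,v}).
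\]
The triples with $f=e_v$ cancel against the components $\varphi_{2,v}$ and $\varphi_{3,v}$. What remains is the standard two-term complex computing $\RHom_{\C Q}(M,N)$. For $M=\C Q$ the cohomology is therefore $\Hom_{\C Q}(M,N)$ in degree zero, via the natural map, and \ref{lem:test} applies.
\end{proof}

\subsection{Sums and Products}
Call a configuration \emph{admissible} if it is obtained from the initial one by a sequence of moves, and all of its loops $u_j$ are constant. By \ref{lem:moves} and \ref{lem:initial}, admissible configurations are embeddings. Call a summand $L\subseteq V$ \emph{constructible} if every admissible configuration can be enlarged by moves to an admissible configuration that has a source with image $L$.

Applying \ref{con:quotient} and then source moves gives the following two rules.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} If $V=L_1\oplus\hdots\oplus L_n$ with each $L_i$ constructible, then every partial sum is constructible. Moreover, any number of distinct sources with that image can be added.
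\item\label{R2} If $L$ and $L'$ are constructible, have constructible complements, and satisfy $L+L'=V$, then $L\cap L'$ is constructible.
\end{enumerate}
In particular, all sums of the summands $\bfe_ie_v\C Q$ are constructible. Every complement needed below is of this form.

\begin{prop}\label{prop:staudt}
If $w$ is a linear combination of paths of positive length, or is a scalar, then $\sfL_{ik}(w)$ is constructible for all $i\neq k$.
\end{prop}
\begin{proof}
Let $Z_{ik}$ be the set of $f\in\C Q$ for which $\sfL_{ik}(f)$ is constructible. Clearly $0\in Z_{ik}$. By \ref{R1} applied to the graph sources, $1\in Z_{12}\cap Z_{13}$. Likewise every arrow $\alpha\colon v\to v'$ belongs to $Z_{12}$, since $\sfL_{12}(\alpha)$ is the sum of the graph source of $\alpha$ and the summands $\bfe_1e_{v''}\C Q$ with $v''\neq v$.

\medskip\noindent\emph{Products.} For $\{i,k,l\}=\{1,2,3\}$,
\[
\sfL_{il}(gf)=\big(\sfL_{ik}(f)\oplus\sfL_{kl}(g)\big)\cap(V_i\oplus V_l).
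\]
The two terms on the right have complements $V_l$ and $V_k$ respectively, and together they span $V$. So \ref{R1} and \ref{R2} give $Z_{kl}Z_{ik}\subseteq Z_{il}$. As $\sfL_{ik}(1)=\sfL_{ki}(1)$, it follows that $1$ belongs to all six sets. Taking $f=1$ or $g=1$ then shows that the six sets are equal. Their common value $Z$ is closed under products.

\medskip\noindent\emph{Sums.} Let $f,g\in Z$, and set $L=(\bfe_1-\bfe_2f-\bfe_3)\,\C Q$. Then
\begin{align*}
L&=\big(\sfL_{12}(f)\oplus V_3\big)\cap\big(\sfL_{13}(1)\oplus V_2\big),\\
\sfL_{12}(f+g)&=\big(L\oplus\sfL_{32}(g)\big)\cap(V_1\oplus V_2).
\end{align*}
In each line, the two terms on the right have complements $V_2$ and $V_3$ respectively, and together they span $V$. Hence $f+g\in Z$. In particular, $Z$ contains all non-negative integers.

\medskip\noindent\emph{Scalars.} Since $0,1,2\in Z$, by \ref{R1} and \ref{con:ruler} we can add a new ruler for $0$. Its loop is zero, so admissibility is preserved. Add also a quotient sink with kernel $V_1\oplus V_2$. For $\theta\in\C\setminus\{0,1,2,3,4\}$, the label $(\theta,0)$ is unused at the ruler. The rows $(1,\theta,0)$ and $(0,0,1)$ are jointly surjective with kernel $\sfL_{21}(\theta)$, so a source move shows that $\theta\in Z$.

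Thus $Z$ is a subalgebra of $\C Q$ that contains all the arrows.
\end{proof}

\subsection{Summary}
\begin{thm}\label{thm:encode}
Let $w\in\C Q$ be a linear combination of paths of positive length. Then there is a configuration $(\cI,\cV)$ with a distinguished sink $*$, such that $\cV$ is an embedding and
\[
\tr_\cV(\sfd u_*)=\sfd w,\qquad\tr_\cV(\sfd u_j)=0\ \text{ for }j\neq*.
\]
\end{thm}
\begin{proof}
By \ref{prop:staudt} and \ref{R1}, there is an admissible configuration containing the six sources required in \ref{con:ruler}. Add a ruler $*$ for $w$. The result is an embedding by \ref{lem:moves}, and $u_*$ acts on $\cV_*=\C Q$ with trace $w$. Every other $u_j$ is constant, so its trace is a linear combination of traces of identity maps of projective modules. These come from $\HH_0(\C)$, and so are killed by $\sfd$ since $\HH_1(\C)=0$.
\end{proof}

\section{Constructing the 3-fold}\label{sec:3fold}

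This section attaches a surface and a 3-fold $\cX$ to an arbitrary incidence datum, then describes $\D(\Qcoh\cX)$ by a twisted tensor algebra.

\subsection{The Tacnodal Curve}
Take two copies $\ell_0$ and $\ell_1$ of $\PP^1$, each with affine coordinate $\theta$. Set $\nu=1/\theta$, and let $\sfT$ be obtained by gluing the two copies along $Z=\Spec\C[\nu]/(\nu^2)$. This is the union of a conic and a tangent line in $\PP^2$, so $\omega_\sfT\cong\cO_\sfT$. The smooth locus of $\sfT$ is $\C\times\{0,1\}$, which is the set of labels in \ref{def:incidence}.

Gluing the two copies of $\cO_{\PP^1}(\infty)$ along $Z$ by the unit $1-\nu u$ gives a line bundle $\cP$ on $\sfT\times\Spec\C[u]$. For a $\C[u]$-module $U$, set $\cP(U)=\cP\otimes_{\C[u]}U$. This is a flat quasi-coherent sheaf on $\sfT$, it is an exact functor of $U$, and there is an exact sequence
\begin{equation}\label{eq:P}
0\to\cP(U)\to\big(U\otimes\cO_{\ell_0}(\infty)\big)\oplus\big(U\otimes\cO_{\ell_1}(\infty)\big)\to U\otimes\cO_Z\to0
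\end{equation}
whose last map is $(f_0,f_1)\mapsto\nu f_0-(1-\nu u)\nu f_1$. The following explains the formula \eqref{eq:ev}.

\begin{lemma}\label{lem:P}
Let $U$ and $U'$ be $\C[u]$-modules.
\begin{enumerate}
\item\label{lem:P1} $\RG(\cP(U))=U\oplus U$ in degree zero, where $(\beta,\beta')$ corresponds to the section whose value at the point $(\theta,\varepsilon)$ is $\beta'+(\theta+\varepsilon u)\beta$.
\item\label{lem:P2} If $U$ is free, then $\RHom_\sfT(\cP(U),\cP(U'))=\Hom_{\C[u]}(U,U')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The last two terms of \eqref{eq:P} have no higher cohomology. On global sections $f_\varepsilon=\beta'_\varepsilon+\theta\beta_\varepsilon$, the last map is
\[
(\beta_0-\beta_1)+\nu(\beta_0'-\beta_1'+u\beta_1).
\]
This is surjective, and its kernel is as stated.

(2) Apply $\RHom_\sfT(\cP(U),-)$ to \eqref{eq:P} for $U'$. Since $\cP(U)$ is flat, and restricts to $U\otimes\cO(\infty)$ on each $\ell_\varepsilon$, adjunction gives the two-term complex
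\[
\Hom(U,U')^{2}\to\Hom(U,U')\otimes\cO_Z,\qquad(\varphi_0,\varphi_1)\mapsto(\varphi_0-\varphi_1)+\nu(u\varphi_1-\varphi_0u).
\]
This is quasi-isomorphic to the endomorphism $\varphi\mapsto u\varphi-\varphi u$ of $\Hom(U,U')$, which computes $\RHom_{\C[u]}(U,U')$.
\end{proof}

\subsection{The Surface}
\begin{prop}\label{prop:surface}
Let $\cI$ be an incidence datum with $J\neq\emptyset$. There is a smooth projective rational surface $S$, pairwise disjoint curves $D_j\cong\sfT$ in $S$ for $j\in J$, and pairwise disjoint effective divisors $E_p$ for $p\in P$, such that the following hold.
\begin{enumerate}
\item\label{surf1} The scheme $E_p\cap D_j$ is the reduced point $\sfl_j(p)$ if $p\in P_j$, and is empty otherwise.
\item\label{surf2} $\RG(\cO_S)=\RG(\cO(E_p))=\C$, and $\RG(\cO(-E_p))=\RG(\cO(E_q-E_p))=0$ for $q\neq p$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $D$ be the disjoint union of copies $D_j$ of $\sfT$. Form $D^+$ from $D$ by identifying, for each $p$, all the points $\sfl_j(p)\in D_j$ to a single point $\bar p$. Embed the projective curve $D^+$ in some $\PP^n$ with $n\geq3$. Let $\Sigma\subset D^+$ consist of the tacnodes, the points $\bar p$, and one further point on each irreducible component.

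For $x\in\Sigma$, the closure of the union of the lines joining $x$ to other points of $D^+$ has dimension at most two, and contains the tangent lines to all branches through $x$. The embedded tangent spaces at the tacnodes also have dimension two. Project from a linear subspace of codimension three that misses all of these. This gives a finite morphism $f\colon D\to\PP^2$ such that, for each $x\in\Sigma$, the scheme-theoretic fibre of $f$ over the image of $x$ is the reduced preimage of $x$ in $D$. In particular, $f$ is birational onto its image, and is a closed immersion over a neighbourhood of the image of each tacnode.

Blow up the images of the points $\bar p$. If $p$ belongs to no $P_j$, blow up instead a new point not on $f(D)$. Then, by further point blow-ups, resolve all singularities of the strict transform of $f(D)$ other than the given tacnodes. On the resulting surface $S$ the strict transform is isomorphic to $D$.

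Let $E_p$ be the total transform of the exceptional curve corresponding to $p$. Its restriction to $D$ is a scheme-theoretic fibre of $f$, which gives \eqref{surf1}. Statement \eqref{surf2} is standard for disjoint $(-1)$-curves on a blow-up of $\PP^2$, and is preserved by pulling back along further blow-ups.
\end{proof}

\subsection{The 3-fold}
\begin{setup}\label{setup}
Let $S$ and $D=\bigsqcup D_j$ be as in \ref{prop:surface}, and let $t\in\mathrm{H}^0(\cO(D))$ be an equation for $D$. Set $\cL=\omega_S(D)$, so that $\cL|_D\cong\omega_D$ is trivial. As $\mathrm{H}^1(\omega_S)=0$, we can choose $\eta\in\mathrm{H}^0(\cL)$ that vanishes nowhere on $D$. Write $z$ and $y$ for the tautological coordinates on the total space of $\cL\oplus\cL^2(-D)$, and define
\[
\cX=\{ty=z(z-\eta)\},
\]
with its affine projection $\pi\colon\cX\to S$.
\end{setup}

Since $\eta$ does not vanish on $D$, the divisor $\pi^{-1}(D)$ is the disjoint union of $\Delta_0=\{t=z=0\}$ and $\Delta_1=\{t=z-\eta=0\}$.

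\begin{lemma}\label{lem:X}
The scheme $\cX$ is obtained from two copies of $\Tot(\omega_S)$ by the gluing \eqref{eq:glue}. It is a smooth, quasi-projective, rational and simply connected \textnormal{3}-fold, with $\omega_\cX\cong\cO_\cX$.
\end{lemma}
\begin{proof}
The function $v=z/t=y/(z-\eta)$ identifies $\cX\setminus\Delta_1$ with $\Tot(\omega_S)$, the inverse being $z=tv$, $y=v(tv-\eta)$. Similarly $v'=(z-\eta)/t=y/z$ identifies $\cX\setminus\Delta_0$ with $\Tot(\omega_S)$. On the overlap, $v'=v-\eta/t$. Thus $\cX$ is smooth and irreducible, and it contains the rational and simply connected variety $\Tot(\omega_S)$ as a dense open subset. It is quasi-projective, being affine and of finite type over $S$. By adjunction, $\omega_\cX$ is the pullback of $\omega_S\otimes\cL^{-1}\otimes\cL^{-2}(D)\otimes\cL^2\cong\cO_S$.
\end{proof}

\subsection{The Filtration}\label{subsec:filtration}
Let $I=\cO_\cX(-\Delta_0)$, and consider the sheaves of $\cO_S$-algebras
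\[
\cA=\pi_*\begin{pmatrix}\cO_\cX&I^{-1}\\I&\cO_\cX\end{pmatrix}\qquad\text{and}\qquad\Lambda=\begin{pmatrix}\cO_S&\cO_S\\\cO_S(-D)&\cO_S\end{pmatrix}.
\]
Since $\pi$ is affine and $I$ is a line bundle, the functor
\begin{equation}\label{eq:morita}
\cF\mapsto\big(\pi_*\cF,\ \pi_*(I\otimes\cF)\big)
\end{equation}
is an equivalence from $\Qcoh\cX$ to quasi-coherent $\cA$-modules.

Over the generic point of $S$, the entries of $\cA$ are polynomials in $z$. Filter $\cA$ by their degree. Write $\omega_\Lambda=\mathscr{H}om_{\cO_S}(\Lambda,\omega_S)$.

\begin{lemma}\label{lem:gr}
The degree zero part of $\cA$ is $\Lambda$. The $\Lambda$-bimodule $\vartheta=\gr_1\cA$ is invertible, multiplication gives $\vartheta^{\otimes_\Lambda n}\cong\gr_n\cA$ for all $n$, and $\omega_\Lambda\otimes_\Lambda\vartheta\cong\Lambda$.
\end{lemma}
\begin{proof}
Work locally on $S$. The ring $\cO_\cX$ is free over $\cO_S[y]$ with basis $1,z$. The ideal $I=(t,z)$ has basis $t,z$, and $I^{-1}=t^{-1}(t,z-\eta)$ has basis $1,(z-\eta)/t$. Multiplying these bases by powers of $y=z(z-\eta)/t$ gives $\cO_S$-bases with exactly one element in each degree $n\geq0$. The leading terms of these elements are
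\[
z^nt^{-\lfloor n/2\rfloor}\ \text{ for }\cO_\cX,\qquad z^nt^{1-\lceil n/2\rceil}\ \text{ for }I,\qquad z^nt^{-\lceil n/2\rceil}\ \text{ for }I^{-1}.
\]
The matrix $\tau=\left(\begin{smallmatrix}0&1\\t&0\end{smallmatrix}\right)$ normalises $\Lambda$ and satisfies $\tau^2=t$, and the above says precisely that $\gr_n\cA=z^n\tau^{-n}\Lambda$. This proves all but the last claim.

Globally $\vartheta=\cL^{-1}\otimes\cJ$, where
\[
\cJ=\begin{pmatrix}\cO_S&\cO_S(D)\\\cO_S&\cO_S\end{pmatrix}
\]
is locally $\tau^{-1}\Lambda$. The matrix trace identifies $\omega_\Lambda$ with $\omega_S\otimes\cJ$. Since $\cJ\otimes_\Lambda\cJ=\Lambda(D)$, we obtain $\omega_\Lambda\otimes_\Lambda\vartheta\cong\omega_S\otimes\cL^{-1}\otimes\Lambda(D)=\Lambda$.
\end{proof}

\subsection{The DG-model}
To pass from sheaves of algebras to DG-algebras, it is convenient to use a commutative resolution of $\cO_S$. By \cite{Jouanolou} there is a Zariski locally trivial affine space bundle $q\colon S'\to S$ with $S'$ affine. Set $\cK=q_*\Omega^\bullet_{S'/S}$. This is a bounded complex of flat quasi-coherent sheaves, and a graded commutative DG $\cO_S$-algebra. It resolves $\cO_S$, by the Poincar\'e lemma. Since $S'$ is affine, the functor $M\mapsto\Gamma(S,\cK\otimes M)$ on complexes of quasi-coherent sheaves is exact, commutes with filtered colimits, and computes $\RG$.

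Fix a vector bundle $\cE$ whose dual generates $\D(\Qcoh S)$; such a bundle exists by \cite{Orlov1}. For complexes $\cN$ and $M$ of quasi-coherent sheaves, set
\[
\cN^\natural=\Gamma(S,\cK\otimes\mathscr{E}nd(\cE)\otimes\cN)\qquad\text{and}\qquad M^\flat=\Gamma(S,\cK\otimes\cE\otimes M).
\]
Let $\cR$ be either $\Lambda$ or $\cA$, and write $\D(\cR)$ for the derived category of quasi-coherent $\cR$-modules. Then $\cR^\natural$ is a DG-algebra, and $\flat$ sends complexes of $\cR$-modules to DG $\cR^\natural$-modules. The object $\cR\otimes\cE^\vee$ is a compact generator of $\D(\cR)$, it is sent to $\cR^\natural$, and $M^\flat\cong\RHom_\cR(\cR\otimes\cE^\vee,M)$. Hence, by the usual d\'evissage,
\begin{equation}\label{eq:flat}
\flat\colon\D(\cR)\xrightarrow{\ \sim\ }\D(\cR^\natural).
\end{equation}

Set $A=\Lambda^\natural$ and $\Theta=\vartheta^\natural$.

\begin{prop}\label{prop:model}
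Under Setup~\textnormal{\ref{setup}}, the following statements hold.
\begin{enumerate}
\item\label{model1} $\mathrm{H}^*(A)$ is finite dimensional, and $A^*\otimes^{\mathbf{L}}_A\Theta\cong A[2]$ as bimodules.
\item\label{model2} There is a twist $(\Theta,c)$ and an equivalence $\D(\Qcoh\cX)\simeq\D(T_A(\Theta,c))$. Under this, restriction to $\D(A)\simeq\D(\Lambda)$ is the functor \eqref{eq:morita}.
\end{enumerate}
\end{prop}
\begin{proof}
For an invertible $\Lambda$-bimodule $\cN$ on which $\cO_S$ acts centrally, the multiplication map $\cN^\natural\otimes^{\mathbf{L}}_AM^\flat\to(\cN\otimes_\Lambda M)^\flat$ is a quasi-isomorphism when $M=\Lambda\otimes\cE^\vee$, and hence for all $M\in\D(\Lambda)$. Taking $M=\cN'\otimes\cE^\vee$ for a second such bimodule $\cN'$ gives a quasi-isomorphism of $A$-bimodules
\begin{equation}\label{eq:monoidal}
\cN^\natural\otimes^{\mathbf{L}}_A\cN'^\natural\to(\cN\otimes_\Lambda\cN')^\natural.
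\end{equation}

(1) Finite dimensionality holds since $\Lambda$ is coherent and $S$ is projective. Choose a quasi-isomorphism $\Gamma(S,\cK\otimes\omega_S)\to\C[-2]$. Together with the product on $\cK$, the trace form on $\mathscr{E}nd(\cE)$ and the evaluation $\omega_\Lambda\otimes\Lambda\to\omega_S$, this gives a pairing $\omega_\Lambda^\natural\otimes A\to\C[-2]$. Since $\cK$ is graded commutative, the pairing defines a map of bimodules $\omega_\Lambda^\natural[2]\to A^*$. This is a quasi-isomorphism by Serre duality on $S$. The claim now follows from \eqref{eq:monoidal} and \ref{lem:gr}.

(2) The filtration on $\cA$ induces an exhaustive filtration on $\cA^\natural$, with graded pieces $(\gr_n\cA)^\natural$. By \ref{lem:gr} and \eqref{eq:monoidal} the hypotheses of \ref{lem:recognise} hold, so $\cA^\natural\simeq T_A(\Theta,c)$ for some $c$. Now combine \eqref{eq:morita} and \eqref{eq:flat}.
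\end{proof}

\section{The Embedding}\label{sec:embed}

Fix an incidence datum $\cI$ with $J\neq\emptyset$, write $B=B_\cI$, and let $\cX$ be as in \ref{setup}. This section embeds $\D(B)$ into $\D(\Lambda)$, determines the transfer of the twist in \ref{prop:model}, and then proves the main theorem.

\subsection{Modules over the Order}
A $\Lambda$-module is a pair of sheaves $(M_0,M_1)$ on $S$, with maps $M_1\to M_0$ and $M_0\to M_1(D)$ whose composites in either order are multiplication by $t$. For $F\in\Qcoh S$ and $G\in\Qcoh D$, define
\[
F^+=(F,F)\qquad\text{and}\qquad G^-=(0,G),
\]
where in $F^+$ the map $M_1\to M_0$ is the identity.

\begin{lemma}\label{lem:pm}
There are natural isomorphisms
\begin{align*}
\RHom_\Lambda(F^+,F'^+)&=\RHom_S(F,F'),&\RHom_\Lambda(F^+,G^-)&=\RHom_S(F,G),\\
\RHom_\Lambda(G^-,G'^-)&=\RHom_D(G,G'),&\RHom_\Lambda(G^-,F^+)&=0.
\end{align*}
If $H$ is a vector bundle on $S$, then $H^+$ and $(H|_D)^-$ are compact in $\D(\Lambda)$.
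\end{lemma}
\begin{proof}
The functor $F\mapsto F^+$ is left adjoint to $M\mapsto M_1$ and right adjoint to $M\mapsto M_0$. All three functors are exact, so the adjunctions pass to derived categories. This gives every isomorphism except that for $\RHom_\Lambda(G^-,G'^-)$, and shows that $H^+$ is compact.

Similarly, the module $(H,H(-D))$ represents the functor $M\mapsto\RHom_S(H,M_0)$. The exact sequence
\[
0\to(H,H(-D))\to H^+\to(H|_D)^-\to0
\]
thus shows that $(H|_D)^-$ is compact, and that
\[
\RHom_\Lambda((H|_D)^-,G'^-)=\RHom_S(H,G')=\RHom_D(H|_D,G').
\]
The sheaves $H|_D$ generate $\D(\Qcoh D)$, and so the remaining isomorphism follows.
\end{proof}

\subsection{Sheaves from Representations}
Let $N$ be a $B$-module. Define a sheaf $F(N)$ on $S$ by the exact sequence
\begin{equation}\label{eq:F}
0\to\bigoplus_{p\in P}N_p\otimes\cO_S\to(N_o\otimes\cO_S)\oplus\bigoplus_{p\in P}N_p\otimes\cO(E_p)\to F(N)\to0,
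\end{equation}
in which the first map is given by $a_p$ and by minus the inclusion $\cO_S\to\cO(E_p)$. Let $G(N)$ be the sheaf on $D$ whose restriction to $D_j$ is $\cP(N_j)$, where $u$ acts as $u_j$.

By \ref{lem:P}\eqref{lem:P1}, the assignment $n\mapsto(b_jn,b_j'n)_j$ defines a map $N_o\otimes\cO_S\to G(N)$. By \ref{prop:surface}\eqref{surf1}, the relations of $B$ say exactly that, for each $p$, its composite with $a_p$ vanishes along $E_p\cap D$. As $G(N)$ is flat over $D$, this composite extends uniquely to $N_p\otimes\cO(E_p)$. We obtain a natural map $F(N)\to G(N)$, and hence a complex of $\Lambda$-modules
\[
\iota(N)=\big[F(N)^+\to G(N)^-\big]
\]
in degrees $0$ and $1$. Note that the $M_0$-component of $\iota(N)$ is $F(N)$.

The functors $F$ and $G$ are exact and commute with direct sums. Therefore the $A$-$B$-bimodule $\cM=\iota(B)^\flat$ is a bounded complex of flat right $B$-modules, and $\cM\otimes_BN=\iota(N)^\flat$.

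\begin{prop}\label{prop:embedding}
The bimodule $\cM$ is perfect over $A\otimes B^{\op}$, and is an embedding.
\end{prop}
\begin{proof}
By \eqref{eq:F}, the bimodule $F(B)^+$ has a two-term resolution by finite sums of objects $H^+\otimes e_xB$, with $H$ a line bundle. On the other hand, $G(B)^-$ is the sum over $j$ of the objects $\cP^-\otimes_{\C[u_j]}e_jB$. The line bundle $\cP$ on $D_j\times\Spec\C[u_j]$ lies in the thick subcategory generated by the objects $H|_{D_j}\otimes\C[u_j]$, with $H$ a vector bundle on $S$. So $G(B)^-$ lies in the thick subcategory generated by the objects $(H|_D)^-\otimes e_jB$. Compactness in \ref{lem:pm} now shows that $\cM$ is perfect over $A\otimes B^{\op}$. As $\mathrm{H}^*(A)$ is finite dimensional, $\cM$ is also perfect over $B$.

By \ref{lem:test} and \eqref{eq:flat}, it remains to show that
\[
N_x=\Hom_B(M,N)\to\RHom_\Lambda(\iota M,\iota N)
\]
is an isomorphism, for every projective $M=Be_x$ and every module $N$. By \ref{lem:pm} there is a triangle
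\begin{equation}\label{eq:triangle}
\RHom_\Lambda(\iota M,\iota N)\to\RHom_S(FM,FN)\oplus\RHom_D(GM,GN)\to\RHom_S(FM,GN)\to
\end{equation}

\medskip\noindent\emph{Case 1: $x=j\in J$.} Here $FM=0$ and $GM=\cP(\C[u_j])$, so the claim is \ref{lem:P}\eqref{lem:P2}.

\medskip\noindent\emph{Case 2: $x=o$ or $x=p\in P$.} Here $FM$ is $\cO_S$ or $\cO(E_p)$ respectively. In both cases, \eqref{eq:F} and \ref{prop:surface}\eqref{surf2} show that the natural map $N_x\to\RHom_S(FM,FN)$ is an isomorphism. By \eqref{eq:triangle}, it thus suffices to show that
\begin{equation}\label{eq:cancel}
\RHom_D(GM,GN)\to\RHom_S(FM,GN)
\end{equation}
is an isomorphism. This can be checked on each $D_j$ separately.

If $x=o$, or if $x=p\notin P_j$, then $M_j$ is free of rank two over $\C[u_j]$, and $FM|_{D_j}=\cO_{D_j}$. By \ref{lem:P}, the map \eqref{eq:cancel} is the identity of $N_j\oplus N_j$.

If $x=p\in P_j$ has label $(\theta,\varepsilon)$, then $M_j$ is generated by $b_ja_p$ and $b'_ja_p$ subject to a single relation, and is free of rank one. By \ref{lem:P}\eqref{lem:P2}, the left hand side of \eqref{eq:cancel} is
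\[
\{(\beta,\beta')\in N_j\oplus N_j\mid\beta'+(\theta+\varepsilon u_j)\beta=0\}.
\]
The right hand side is the cohomology of $\cP(N_j)(-\sfl_j(p))$. By \ref{lem:P}\eqref{lem:P1}, evaluation of global sections at $\sfl_j(p)$ is surjective, and its kernel is this same subspace. So \eqref{eq:cancel} is again an isomorphism.
\end{proof}

\subsection{Determining the Twist}
The twist in \ref{prop:model} has not been computed, and it will not need to be.

\begin{thm}\label{thm:incidence}
There are non-zero scalars $\gamma_j$ for $j\in J$, and a fully faithful functor
\[
\Phi_\cI\colon\D\Big(\Pi\big(B,\textstyle\sum_j\gamma_j\,\sfd u_j\big)\Big)\to\D(\Qcoh\cX),
\]
such that $\pi_*\Phi_\cI(N)\cong F(N)$, where on the right $N$ is viewed as a complex of $B$-modules. The functor lifts to the \textnormal{DG}-enhancements, commutes with direct sums, and has a left adjoint.
\end{thm}
\begin{proof}
By \ref{prop:model}\eqref{model1} and \ref{prop:embedding}, the hypotheses of \ref{prop:gor} hold. Since $B$ is smooth, the transfer of $(\Theta,c)$ along $\cM$ is therefore isomorphic to $(B^![2],c')$ for some $c'\in\HH_1(B)$. By \ref{prop:lift} and \ref{prop:model}\eqref{model2}, we obtain a functor $\Phi_\cI\colon\D(\Pi(B,c'))\to\D(\Qcoh\cX)$ whose composite with \eqref{eq:morita} is $\iota$. Taking $M_0$-components gives $\pi_*\Phi_\cI\cong F$. Thus $\Phi_\cI$ has all the stated properties, and it remains to identify $c'$.

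By \ref{lem:BI}, we may write $c'=\sfd\big(\sum_jg_j(u_j)\big)$, where the $g_j$ have no constant term. Fix $j$. The projective module $Be_j=\C[u_j]$ is concentrated at the vertex $j$. As a $B$-$\C[u_j]$-bimodule it is an embedding, and the associated trace map sends $c'$ to $\sfd g_j$. Let $\Gin_j$ be the Ginzburg DG-algebra of the one-loop quiver with potential $g_j$. By \ref{prop:lift}, \ref{lem:smooth} and \eqref{eq:Keller}, there is a fully faithful functor
\[
\D(\Gin_j)\to\D(\Pi(B,c'))\xrightarrow{\ \Phi_\cI\ }\D(\Qcoh\cX).
\]
Its composite with $\pi_*$ is zero, since $F$ kills all modules concentrated at $j$. But $\pi$ is affine, so $\pi_*$ kills no non-zero object. Hence $\D(\Gin_j)=0$, and in particular
\[
\C[u_j]/(g_j')=\mathrm{H}^0(\Gin_j)=0.
\]
So the derivative $g_j'$ is a non-zero scalar $\gamma_j$, and $g_j=\gamma_ju_j$.
\end{proof}

\subsection{Summary}
We can now prove the theorem from the introduction.

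\begin{thm}\label{thm:main}
Let $Q$ be a finite quiver and $W$ a polynomial potential. There is a \textnormal{3}-fold $\pi\colon\cX\to S$ as in \textnormal{\ref{setup}}, and a fully faithful functor $\Phi\colon\D(\Gin(Q,W))\to\D(\Qcoh\cX)$, such that the following hold.
\begin{enumerate}
\item $\Phi$ lifts to the \textnormal{DG}-enhancements, commutes with direct sums, and has a left adjoint.
\item $\Phi$ is t-exact.
\item If $N$ is a $\Jac(W)$-module of dimension $n<\infty$, then $\Phi(N)$ is a coherent sheaf whose support is finite over $S$, and $\pi_*\Phi(N)$ is a vector bundle of rank $3n$.
\end{enumerate}
\end{thm}
\begin{proof}
Cycles of length zero do not affect $\Gin$, so we may assume that $W$ has none. Apply \ref{thm:encode} to $w=W$, to obtain $(\cI,\cV)$ and the sink $*$. Let $\cX$ be the 3-fold attached to $\cI$, and let the $\gamma_j$ be as in \ref{thm:incidence}. Then
\[
\tr_\cV\big(\textstyle\sum_j\gamma_j\,\sfd u_j\big)=\sfd(\gamma_*W).
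\]
By \ref{prop:lift} and \ref{lem:smooth}, the embedding $\cV$ lifts to a fully faithful functor from $\D(\Pi(\C Q,\sfd(\gamma_*W)))$ to the source of $\Phi_\cI$. Since $\gamma_*\neq0$, by \eqref{eq:Keller} the former category is $\D(\Gin(Q,W))$. Composing with $\Phi_\cI$ gives a fully faithful functor $\Phi$, which satisfies (1) and
\begin{equation}\label{eq:push}
\pi_*\Phi(N)\cong F(\cV\otimes_{\C Q}N).
\end{equation}

The right hand side of \eqref{eq:push} is an exact functor of $N$, and $\pi_*$ is exact and faithful on $\Qcoh\cX$. This proves (2).

For (3), the $B$-module $\cV N$ is finite dimensional, it has dimension $3n$ at the vertex $o$, and all its maps $a_p$ are injective. The $E_p$ are disjoint. Thus, by \eqref{eq:F}, locally on $S$ the sheaf $F(\cV N)$ is isomorphic to $\cO(E_p)^{m}\oplus\cO_S^{3n-m}$ for some $p$ and $m$. So $\pi_*\Phi(N)$ is a vector bundle of rank $3n$. A quasi-coherent sheaf on $\cX$ with coherent pushforward to $S$ is coherent, and has support finite over $S$.
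\end{proof}

\begin{remark}
Concretely, $\Phi(N)$ is the spectral sheaf of a meromorphic Higgs bundle on $S$. Multiplication by $z$ gives a map $\varphi\colon F\to F\otimes\omega_S(D)$ on $F=\pi_*\Phi(N)$, and the equation of $\cX$ says that $\varphi(\varphi-\eta)$ vanishes along $D$. The bundle $F(\cV N)$ is defined for every finite dimensional representation $N$ of $Q$, and the proof shows that the relations of $\Jac(W)$ are what allow $\iota(\cV N)$ to lift to $\cX$.
\end{remark}

\section{Corollaries}\label{sec:cor}

Throughout this section, $\cX$ and $\Phi$ are as in \ref{thm:main}. Since $\Phi$ is t-exact and fully faithful, it restricts to an exact and fully faithful functor
\begin{equation}\label{eq:heart}
\Phi\colon\Mod\Jac(W)\to\Qcoh\cX,
\end{equation}
which commutes with direct sums, and whose essential image is closed under extensions.

\subsection{B-side Models}
\begin{cor}\label{cor:mirror}
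The functor $\Phi$ identifies $\Dfd(\Gin)$ with a full triangulated subcategory of $\Db(\coh\cX)$, consisting of compactly supported objects. In particular, if $W$ has no cycles of length one, then the sheaves $\cF_v=\Phi(\sfS_v)$ generate a subcategory equivalent to $\cD_W$.
\end{cor}
\begin{proof}
The category $\Dfd(\Gin)$ is generated by the finite dimensional $\Jac(W)$-modules, so this follows from \ref{thm:main}(3).
\end{proof}

\subsection{NC Deformation Theory}
Recall from e.g.\ \cite{Kawamata} that a collection of sheaves $\{\cF_v\}$ is \emph{simple} if $\dim\Hom(\cF_v,\cF_{v'})=\delta_{vv'}$. Its NC deformation functor takes a finite dimensional $\C^{Q_0}$-augmented algebra $R$, with nilpotent augmentation ideal, to the isomorphism classes of sheaves with a flat right $R$-action, equipped with an identification of their reduction with $\bigoplus\cF_v$. The hull of this functor is the NC deformation algebra.

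\begin{cor}\label{cor:NC}
Suppose that all cycles in $W$ have length at least three. Then the sheaves $\cF_v=\Phi(\sfS_v)$ form a simple collection, and the following hold.
\begin{enumerate}
\item The \textnormal{DG}-algebras $\RHom_\cX(\bigoplus\cF_v,\bigoplus\cF_v)$ and $\RHom_{\Gin}(\bigoplus\sfS_v,\bigoplus\sfS_v)$ are quasi-isomorphic.
\item The \textnormal{NC} deformation algebra of $\{\cF_v\}$ is the completion of $\Jac(W)$ at the ideal generated by the arrows.
\end{enumerate}
\end{cor}
\begin{proof}
Simplicity and (1) hold since $\Phi$ is fully faithful and lifts to the DG-enhancements.

For (2), a deformation of $\bigoplus\cF_v$ over $R$ is an iterated extension of the $\cF_v$, so has the form $\Phi(N)$. By full faithfulness, an action of $R$ on $\Phi(N)$ is the same as an action on $N$. Further, $\Phi(N\otimes_RK)\cong\Phi(N)\otimes_RK$ for every $R$-module $K$. As \eqref{eq:heart} is exact and faithful, $N$ is flat over $R$ if and only if $\Phi(N)$ is. Hence the deformation functor of $\{\cF_v\}$ equals that of the $\Jac(W)$-modules $\{\sfS_v\}$.

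A deformation of the latter is isomorphic to $R$ as a right module, and so is given by an augmented homomorphism $\Jac(W)\to R$, up to conjugation. The hull is therefore the completion of $\Jac(W)$.
\end{proof}

The minimal model of the DG-algebra in (1) is the $\Ainf$-algebra whose higher products are the coefficients of $W$; see \cite[\S A.15]{Keller}. For $d$-loop quivers, \ref{cor:NC} says that every polynomial potential of order at least three in $d$ noncommuting variables is the potential of a single simple sheaf.

\begin{remark}\label{rem:formal}
By Hua--Zhou \cite[3.16]{HZ}, a formal potential over $\C$ whose complete Jacobi algebra is finite dimensional becomes a polynomial after a formal change of variables. Such a change does not alter the complete Ginzburg DG-algebra up to isomorphism. So the statement on $\cD_W$ in \ref{cor:mirror}, and all of \ref{cor:NC}, hold also for these formal potentials.
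\end{remark}

\subsection{Moduli Spaces}
Write $\mathfrak{M}_\cX$ for the stack of coherent sheaves on $\cX$ with proper support, and $\mathfrak{M}_{\mathbf{n}}$ for the stack of $\Jac(W)$-modules with dimension vector $\mathbf{n}$. The latter is the critical locus of the trace of $W$ on the stack of representations of $Q$. Both are algebraic stacks, locally of finite type.

\begin{cor}\label{cor:moduli}
For every $\mathbf{n}$, the functor $\Phi$ induces an open immersion $\mathfrak{M}_{\mathbf{n}}\to\mathfrak{M}_\cX$.
\end{cor}
\begin{proof}
Let $R$ be a commutative $\C$-algebra of finite type, and $N$ a $\Jac(W)\otimes R$-module that is finitely generated projective over $R$. As in the proof of \ref{cor:NC}, $\Phi(N)$ is a sheaf on $\cX\times\Spec R$ that is flat over $R$, and its formation commutes with base change. By \eqref{eq:push}, its pushforward to $S\times\Spec R$ is coherent, so it is coherent with proper support. This defines the morphism of stacks, which is a monomorphism since \eqref{eq:heart} is fully faithful.

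Let $K\subset R$ be an ideal with $K^2=0$. Suppose that $\cF$ is a flat family over $R$ whose restriction to $R/K$ is $\Phi(N)$. Then $\cF$ is an extension of $\Phi(N)$ by $\Phi(N\otimes_{R/K}K)$, and so $\cF\cong\Phi(N')$. As before, $N'$ inherits a flat action of $R$, and $N'/KN'\cong N$. Thus the morphism is smooth. A smooth monomorphism is an open immersion.
\end{proof}

\subsection{Obstructions}
The following records why the main features of \ref{thm:main} are needed. The Euler form arguments are standard; compare \cite{BR}. Write $\mathsf{A}_Q$ for the adjacency matrix of $Q$.

\begin{prop}\label{prop:limits}
Suppose that $W$ has no cycles of length one. Let $Y$ be a smooth projective \textnormal{3}-fold of Picard number $\rho$, and suppose that $\cD_W$ embeds fully faithfully into $\Db(\coh Y)$.
\begin{enumerate}
\item If the image of every $\sfS_v$ has support of dimension at most one, then $\mathsf{A}_Q$ is symmetric.
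\item The rank of $\mathsf{A}_Q-\mathsf{A}_Q^{\mathsf{T}}$ is at most $2\rho+2$.
\end{enumerate}
Furthermore, the \textnormal{2-CY} category generated by the vertex simples of the quiver with three vertices, two loops at each, and no other arrows, does not embed into the derived category of any smooth projective surface.
\end{prop}
\begin{proof}
Up to sign, the Euler form of $\cD_W$ in the basis $\sfS_v$ is $\mathsf{A}_Q-\mathsf{A}_Q^{\mathsf{T}}$. By Riemann--Roch, the Euler form of $Y$ vanishes on pairs of objects supported in codimension at least two, which gives (1). It also factors through the group of cycles modulo numerical equivalence, which has rank $2\rho+2$. This gives (2).

In the last statement, the three simple objects satisfy $\chi(\sfS_v,\sfS_{v'})=-2\delta_{vv'}$. On a smooth projective surface, by Riemann--Roch and the Hodge index theorem, the symmetrised Euler form has at most two negative eigenvalues.
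\end{proof}

Passing to a smooth compactification, the same statements hold for compactly supported objects on quasi-projective varieties. Thus no single 3-fold can serve for all quivers, and three is the smallest dimension in which a theorem like \ref{thm:main} can hold.

\begin{thebibliography}{BW3}

\bibitem[BR]{BR}
P.~Belmans, T.~Raedschelders, \emph{Embeddings of algebras in derived categories of surfaces}, Proc.\ Amer.\ Math.\ Soc.\ \textbf{145} (2017), 2757--2770.

\bibitem[B1]{Bi}
S.~Bi, \emph{On the Type E case of the Brown--Wemyss realization conjecture}, {\sf arXiv:2611.25467}.

\bibitem[B2]{Broomhead}
N.~Broomhead, \emph{Dimer models and Calabi--Yau algebras}, Mem.\ Amer.\ Math.\ Soc.\ \textbf{215} (2012), no.~1011.

\bibitem[BW1]{BW1}
G.~Brown, M.~Wemyss, \emph{Derived deformation theory of crepant curves}, {\sf arXiv:2310.06133}.

\bibitem[BW2]{BW2}
G.~Brown, M.~Wemyss, \emph{Local normal forms of noncommutative functions}, {\sf arXiv:2111.05900}.

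\bibitem[BW3]{BW3}
G.~Brown, M.~Wemyss, \emph{The classification of smooth 3-fold flops}, {\sf arXiv:2610.31073}.

\bibitem[DDP]{DDP}
D.-E.~Diaconescu, R.~Donagi, T.~Pantev, \emph{BPS states, torus links and wild character varieties}, Comm.\ Math.\ Phys.\ \textbf{359} (2018), 1027--1078.

\bibitem[F]{Fieseler}
K.-H.~Fieseler, \emph{On complex affine surfaces with $\C^+$-action}, Comment.\ Math.\ Helv.\ \textbf{69} (1994), 5--27.

\bibitem[G]{Ginz}
V.~Ginzburg, \emph{Calabi--Yau algebras}, {\sf arXiv:math/0612139}.

\bibitem[HZ]{HZ}
Z.~Hua, G.-S.~Zhou, \emph{Noncommutative Mather--Yau theorem and its applications to Calabi--Yau algebras}, {\sf arXiv:1803.06128}.

\bibitem[J]{Jouanolou}
J.-P.~Jouanolou, \emph{Une suite exacte de Mayer--Vietoris en K-th\'eorie alg\'ebrique}, Algebraic K-theory I, 293--316, Lecture Notes in Math.\ \textbf{341}, Springer, 1973.

\bibitem[K1]{Kawamata}
Y.~Kawamata, \emph{On multi-pointed non-commutative deformations and Calabi--Yau threefolds}, Compos.\ Math.\ \textbf{154} (2018), 1815--1842.

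\bibitem[K2]{Keller}
B.~Keller, \emph{Deformed Calabi--Yau completions}, with an appendix by M.~Van den Bergh, J.\ Reine Angew.\ Math.\ \textbf{654} (2011), 125--180.

\bibitem[KM]{KM}
T.~Kinjo, N.~Masuda, \emph{Global critical chart for local Calabi--Yau threefolds}, {\sf arXiv:2112.10052}.

\bibitem[KPY]{KPY}
L.~K\"uhne, R.~Pendavingh, G.~Yashfe, \emph{Von Staudt constructions for skew-linear and multilinear matroids}, Comb.\ Theory \textbf{3} (2023), no.~1.

\bibitem[M]{Mnev}
N.~E.~Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Topology and geometry, Rohlin Seminar, 527--543, Lecture Notes in Math.\ \textbf{1346}, Springer, 1988.

\bibitem[NRS]{NRS}
A.~Neeman, A.~Ranicki, A.~Schofield, \emph{Representations of algebras as universal localizations}, Math.\ Proc.\ Cambridge Philos.\ Soc.\ \textbf{136} (2004), 105--117.

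\bibitem[O1]{Orlov1}
D.~Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc.\ Math.\ J.\ \textbf{9} (2009), no.~1.

\bibitem[O2]{Orlov2}
D.~Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories}, Adv.\ Math.\ \textbf{302} (2016), 59--105.

\bibitem[S1]{Segal}
E.~Segal, \emph{The $\Ainf$ deformation theory of a point and the derived categories of local Calabi--Yaus}, J.\ Algebra \textbf{320} (2008), 3232--3268.

\bibitem[S2]{Smith1}
I.~Smith, \emph{Quiver algebras as Fukaya categories}, Geom.\ Topol.\ \textbf{19} (2015), 2557--2617.

\bibitem[S3]{Smith2}
I.~Smith, \emph{Floer theory of higher rank quiver 3-folds}, {\sf arXiv:2002.10735}.

\bibitem[V]{Vakil}
R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent.\ Math.\ \textbf{164} (2006), 569--590.

\bibitem[W]{Wemyss}
M.~Wemyss, \emph{The taming of 3-fold flops}, {\sf arXiv:2610.31079}.

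\end{thebibliography}
\end{document}
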